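\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}

\begin{document}

\title[Almost commuting matrices relative to a subalgebra]{Almost commuting matrices relative to a subalgebra, and the Paulsen problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two Hermitian matrices with a small commutator are close to commuting ones, whether their entries are real, complex or quaternionic. We ask what remains true when only the conditional expectation of the commutator onto a subalgebra is small. We prove a square-root estimate in the operator norm, uniform in the matrix size, as long as no irreducible block of the subalgebra fills nearly all of the space. Over $\mathbb C$, this condition is necessary for proper subalgebras.

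The same method settles the Paulsen problem in the operator norm. An $\epsilon$-nearly equal norm Parseval frame of $m>d$ vectors in dimension $d$ lies within $C\sqrt{\epsilon m/(m-d)}$ of an exact one, and its squared Frobenius distance is at most $C\epsilon d$. Both orders are optimal. We obtain similar estimates for almost unital channels and for projections with almost scalar sum.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Approximate representations}

Let $\A$ be $\mathbb R$, $\mathbb C$ or $\mathbb H$, and let $E$ be the trace-preserving conditional expectation of a matrix algebra over $\A$ onto a subalgebra. We study two sets of relations:
\[
\boxed{\mathcal C_\delta\quad
\begin{array}{c}
X_r^*=X_r\\[2pt]
\|E(X_1X_2-X_2X_1)\|\le\delta
\end{array}}
\qquad
\boxed{\mathcal P_\epsilon\quad
\begin{array}{c}
\|xx^*-I\|\le\epsilon\\[2pt]
\|\tfrac md E(x^*x)-I\|\le\epsilon
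\end{array}}
\]
The unknowns in $\mathcal C_\delta$ are two square matrices, and the unknown in $\mathcal P_\epsilon$ is one $d$-by-$m$ matrix. For each set we ask how far an approximate representation can be from an exact one, in the operator norm and independently of the size.

When $E$ is the identity map, $\mathcal C_\delta$ describes almost commuting Hermitian matrices. Lin \cite{Lin} proved that these are close to commuting ones, and Kachkovskiy and Safarov \cite{KS} found the optimal rate. Loring and S\o rensen treated real and quaternionic matrices \cite{LS1}, and then the sphere and the torus, where a class in $K$-theory is the only obstruction \cite{LS2}. For a quantitative theorem on the complex torus, see \cite{DHK}.

When $E$ takes the diagonal, $\mathcal P_\epsilon$ says that the columns of $x$ form an \emph{$\epsilon$-nearly equal norm Parseval frame}. Bounding the squared Frobenius distance to an exact frame is the Paulsen problem. After partial results in \cite{BC,CFM}, Kwok, Lau, Lee and Ramachandran \cite{KLLR} obtained $O(\epsilon d^{13/2})$, the first general bound independent of $m$. Hamilton and Moitra \cite{HM} improved this to $O(\epsilon d^2)$. The known lower bound has order $\epsilon d$, and that order is reached in certain ranges of the parameters in \cite{Ra}. To our recollection Lau and Ramachandran have announced it in general. We have not seen their proof, and we claim no priority for the Frobenius estimate. Our main claim is the stronger estimate in the operator norm, for which we know of no earlier dimension-free bound.

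\subsection{Structured matrices and subalgebras}

Put $k=\dim_{\mathbb R}\A$. For a matrix over $\A$, we write $\Tr$ for the real part of the sum of the diagonal entries. The norms $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the operator, trace and Frobenius norms, none of them normalized. The positive and negative parts of a Hermitian $a$ are $a_\pm\ge0$.

The space $\M_{d,m}(\A)$ is Euclidean under $\langle x,y\rangle=\Tr(x^*y)$. Maps between spaces of matrices are regarded as real-linear, and their traces and trace norms are computed over $\mathbb R$. We use two consequences of diagonalization.
\begin{itemize}
\item If $h,h'$ are Hermitian with eigenvalues $\lambda_i,\nu_j$, then $\eta\mapsto h\eta-\eta h'$ has eigenvalues $\lambda_i-\nu_j$, each repeated $k$ times.
\item The map $\eta\mapsto A\eta B$ has trace norm $k\|A\|_1\|B\|_1$.
\end{itemize}

By a \emph{subalgebra} we mean a unital one of the form
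\begin{equation}\label{eq:standard}
\bigoplus_l \M_{n_l}(\A)\otimes I_{m_l}.
\end{equation}
Over $\mathbb C$, every unital $*$-subalgebra is unitarily equivalent to one of these. The expectation $E$ is the orthogonal projection onto the subalgebra.

\subsection{Projections of uniform density}

If $xx^*=I$, then $P=x^*x$ is a projection of rank $d$. Think of it as the Fermi projection of $d$ particles on $m$ sites. Its diagonal is the particle density, so the Paulsen problem asks whether a state of nearly uniform density is near one of exactly uniform density. Real or quaternionic entries express the two kinds of time reversal symmetry. The Frobenius norm bounds the total change in the occupied states, while the operator norm bounds the change in every one of them. This is the distinction drawn in \cite{LS2} between total and maximum Wannier spread.

\subsection{The margins}

For the relations studied here, a dimension count takes the place of a $K$-theoretic index. For a subalgebra $\mathcal N\subseteq\M_n(\A)$ as in \eqref{eq:standard}, put
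\[
\theta(\mathcal N)=1-\max_l\frac{n_l}{n}.
\]
This vanishes only when $\mathcal N=\M_n(\A)$. For a subalgebra $\mathcal B\subseteq\M_m(\A)$, put
\[
\theta(d,\mathcal B)=1-\frac dm-\frac\beta d,
\qquad
\beta=\max\Bigl\{\frac{n_l}{m_l}: n_l\ge2\Bigr\},
\]
with $\beta=0$ if every $n_l$ is $1$. For example, if $\mathcal B=\M_n(\A)\otimes I_r$ with $n\ge2$, then $dm\,\theta=dm-d^2-n^2$. This is the number of entries of $x$ less the dimensions of the two algebras that act on it.

\subsection{Main theorems}

We first recall the case of margin zero. It is not used in our proofs.

\begin{thm}[\cite{KS}]\label{thm:KS}
There is an absolute constant $C$ such that complex Hermitian matrices with $\|[X_1,X_2]\|\le\delta$ lie within $C\delta^{1/2}$ of commuting Hermitian matrices.
\end{thm}

A positive margin gives more, since we can prescribe the value of the commutator.

\begin{thm}\label{thm:relative}
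Let $\mathcal N\subseteq\M_n(\A)$ be a subalgebra with $\theta=\theta(\mathcal N)>0$. If $\A=\mathbb H$, assume $\theta n\ge8$. Let $X_1,X_2\in\M_n(\A)$ be Hermitian, and let $T\in\mathcal N$ be skew-Hermitian, with complex trace zero if $\A=\mathbb C$. Then there are Hermitian $Y_1,Y_2\in\M_n(\A)$ with $E[Y_1,Y_2]=T$ and
\[
\|Y_r-X_r\|\le 2\cdot10^7\,\theta^{-3/2}\,\bigl\|E[X_1,X_2]-T\bigr\|^{1/2}\qquad(r=1,2).
\]
\end{thm}

The dependence on $\theta$ cannot be removed, even for $T=0$.

\begin{thm}\label{thm:counter}
Let $\mathcal N\subseteq\M_n(\mathbb C)$ have $0<\theta=\theta(\mathcal N)\le\frac16$. There is a representation of $\mathcal C_{2\theta}$ with $\|X_r\|\le3$ such that every representation $Y_1,Y_2$ of $\mathcal C_0$ has $\max_r\|Y_r-X_r\|>\frac1{20}$.
\end{thm}

These three theorems decide the question over $\mathbb C$. The relations $\mathcal C_\delta$ are uniformly stable over a family of subalgebras if and only if the nonzero margins in the family are bounded away from zero. Thus Lin's theorem is an isolated case: it fails for the subalgebras nearest to the full algebra and holds again for the smaller ones.

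We turn to the second set of relations.

\begin{thm}\label{thm:coisometry}
Let $\mathcal B\subseteq\M_m(\A)$ be a subalgebra with $\theta=\theta(d,\mathcal B)>0$, and let $\epsilon\le10^{-7}\theta$. For every representation $x\in\M_{d,m}(\A)$ of $\mathcal P_\epsilon$ there is a representation $y\in\M_{d,m}(\A)$ of $\mathcal P_0$ with
\[
\|y-x\|\le2\cdot10^7\,\theta^{-3/2}\epsilon^{1/2}.
\]
\end{thm}

\begin{thm}\label{thm:Paulsen}
There is an absolute constant $C$ with the following property. Let $m>d\ge1$ and $0<\epsilon\le1$, and suppose the columns $x_j$ of $x\in\M_{d,m}(\A)$ satisfy
\[
\Bigl\|\sum_jx_jx_j^*-I\Bigr\|\le\epsilon,\qquad
\Bigl|\|x_j\|^2-\frac dm\Bigr|\le\epsilon\frac dm .
\]
Then there is $y\in\M_{d,m}(\A)$ with $\sum_jy_jy_j^*=I$ and $\|y_j\|^2=d/m$ for all $j$, such that
\[
\|y-x\|^2\le C\,\frac{\epsilon m}{m-d}
\qquad\text{and}\qquad
\sum_j\|y_j-x_j\|^2\le C\epsilon d .
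\]
Both estimates are optimal up to the value of $C$.
\end{thm}

The proofs are variational. We minimize a smoothed norm of the defect plus a multiple of a smoothed norm of the displacement. If the defect has not been halved, the first-order condition gives a Hermitian matrix that almost fixes the minimizer. The second-order condition bounds the negative eigenvalues of its action, and a positive margin violates that bound.

Several ingredients are borrowed. Penalizing the displacement is Ekeland's idea \cite{Ek}. The smoothing is the resolvent barrier of \cite{BSS}, in the regularized form of \cite{ALO}; see also \cite{LWZ}. Comparing negative weights in a representation with those in the Lie algebra is how Kirwan \cite{Ki} computes the Morse indices of a moment map. Perturbing a frame in directions that preserve its constraints to first order is central to \cite{KLLR}. What we add is a version of the weight comparison, Lemma~\ref{lem:weights}, that is stable in the trace norm.

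\section{Smoothing the operator norm}

For Hermitian $A\in\M_d(\A)$ and $\sigma>0$, define
\[
f_\sigma(A)=\min_{z>\lambda_{\max}(A)}\Bigl(z+\frac{\sigma^2}{d}\Tr(z-A)^{-1}\Bigr).
\]
The function of $z$ is strictly convex and tends to infinity at both ends. At its minimizer, put $R=(z-A)^{-1}$ and $\varrho_\sigma(A)=\sigma^2R^2/d$.

\begin{lem}\label{lem:smooth}
The function $f_\sigma$ is continuous. With $\varrho=\varrho_\sigma(A)$, the following hold.
\begin{enumerate}
\item $\lambda_{\max}(A)\le f_\sigma(A)\le\lambda_{\max}(A)+2\sigma$.
\item $\varrho\ge0$, $\Tr\varrho=1$ and $\Tr(\varrho A)\ge\lambda_{\max}(A)-\sigma$.
\item There is an operator $Q\ge0$ on $\M_d(\A)$ with $\Tr Q\le kd/\sigma$ such that, for Hermitian $Z\to0$,
\[
f_\sigma(A+Z)\le f_\sigma(A)+\Tr(\varrho Z)+\langle QZ,Z\rangle+O(\|Z\|^3).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The function is monotone and satisfies $f_\sigma(A+t)=f_\sigma(A)+t$, so it is $1$-Lipschitz. The choice $z=\lambda_{\max}(A)+\sigma$ proves (1).

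At the minimizer the derivative in $z$ vanishes, which says $\Tr\varrho=1$. Then $\Tr R\le(d\Tr R^2)^{1/2}=d/\sigma$, and
\[
\Tr(\varrho A)=z-\frac{\sigma^2}d\Tr R\ge z-\sigma .
\]
For (3), keep $z$ fixed and expand $(z-A-Z)^{-1}$ to second order. This gives the inequality with $QZ=\varrho ZR$, and $\Tr Q=k\Tr\varrho\,\Tr R\le kd/\sigma$.
\end{proof}

In the rest of this section $d\le m$, and $\mathcal Z$ is a closed subset of $\M_{d,m}(\A)$. We are given a polynomial map $F$ from $\M_{d,m}(\A)$ to the Hermitian $d$-by-$d$ matrices, with $\Tr F=0$ on $\mathcal Z$. For $\delta,s>0$, call $x_0\in\mathcal Z$ \emph{$(\delta,s)$-stuck} if $\|F(x_0)\|\le\delta$ and $\|F\|>\delta/2$ at every point of $\mathcal Z$ within $3s$ of $x_0$.

\begin{lem}\label{lem:stuck}
Suppose $\mathcal Z$ has a $(\delta,s)$-stuck point. Then there is $x\in\mathcal Z$ with $\|F(x)\|\le5\delta$ for which
\[
h=\varrho_{\delta/8}(F(x))-\varrho_{\delta/8}(-F(x))
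\]
satisfies $\Tr h=0$ and $1\le\|h\|_1\le2$. There are also $w\in\M_{d,m}(\A)$ and positive operators $H$ on $\M_{d,m}(\A)$ and $Q$ on $\M_d(\A)$, with
\begin{equation}\label{eq:bounds}
\|w\|_1\le\frac{3\delta}s,\qquad
\Tr H\le21km\,\frac\delta{s^2},\qquad
\Tr Q\le\frac{16kd}\delta,
\end{equation}
such that for $x+\eta\in\mathcal Z$ and $Z=F(x+\eta)-F(x)$, as $\eta\to0$,
\begin{equation}\label{eq:variation}
0\le\Tr(hZ)+\langle QZ,Z\rangle-2\langle w,\eta\rangle+\langle H\eta,\eta\rangle+O(\|\eta\|^3).
\end{equation}
\end{lem}

\begin{proof}
Let $x_0$ be stuck. Put $\sigma=\delta/8$ and $\kappa=\delta/s^2$, and let $x$ minimize
\[
\Phi(x)=f_\sigma(F(x))+f_\sigma(-F(x))+\kappa f_{s^2}\bigl((x-x_0)(x-x_0)^*\bigr)
\]
over $\mathcal Z$. Write $\xi=x-x_0$, and let $\Delta$ be the difference between the largest and smallest eigenvalues of $F(x)$. As $F(x)$ has trace zero, $\Delta\ge\|F(x)\|$. By Lemma~\ref{lem:smooth}(1),
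\[
\Delta+\kappa\|\xi\|^2\le\Phi(x)\le\Phi(x_0)\le2\delta+4\sigma+2\delta\le5\delta .
\]
The first inequality holds throughout $\mathcal Z$, so the minimum does exist. We get $\|F(x)\|\le5\delta$ and $\|\xi\|\le\sqrt5\,s$. Since $x_0$ is stuck, $\Delta>\delta/2$.

Clearly $\Tr h=0$ and $\|h\|_1\le2$. Lemma~\ref{lem:smooth}(2) and $\Tr h=0$ give
\[
\Delta-\delta/4\le\Tr(hF(x))\le\|h\|_1\Delta/2,
\]
so $\|h\|_1\ge1$.

Now apply Lemma~\ref{lem:smooth}(3) to each term in $\Phi(x+\eta)-\Phi(x)\ge0$. The first two terms contribute $\Tr(hZ)+\langle QZ,Z\rangle$, with $\Tr Q\le2kd/\sigma$. For the third, let $\varrho'$ and $Q'$ belong to $\xi\xi^*$ and the parameter $s^2$, and put $L\eta=\eta\xi^*+\xi\eta^*$. Its contribution is
\[
2\kappa\langle\varrho'\xi,\eta\rangle+\kappa\langle\varrho'\eta,\eta\rangle+\kappa\langle Q'L\eta,L\eta\rangle .
\]
Take $w=-\kappa\varrho'\xi$ and $H\eta=\kappa\varrho'\eta+\kappa L^*Q'L\eta$. Then $\|w\|_1\le\sqrt5\,\kappa s$. Since $\|L\|^2\le20s^2$, we also have $\Tr H\le\kappa(km+20kd)$.
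\end{proof}

Given $0<\theta\le1$ and $\delta>0$, we always choose
\begin{equation}\label{eq:parameters}
K=10^6,\qquad s=K\theta^{-3/2}\delta^{1/2},\qquad\zeta=(\theta\delta/K)^{1/2}.
\end{equation}
With $w$ as in Lemma~\ref{lem:stuck}, this gives
\begin{equation}\label{eq:small}
\frac{\delta}{s^2}\le\frac\theta{K^2},\qquad
\frac{\zeta^2}\delta=\frac\theta K,\qquad
\frac{\|w\|_1}\zeta\le\frac{3\theta}{\sqrt K}.
\end{equation}

\begin{lem}\label{lem:iterate}
Suppose that for every $\delta\le\delta_0$ there is no $(\delta,s)$-stuck point, with $s$ as in \eqref{eq:parameters}. Then every $x_0\in\mathcal Z$ with $\|F(x_0)\|\le\delta_0$ lies within $11K\theta^{-3/2}\delta_0^{1/2}$ of a zero of $F$ in $\mathcal Z$.
\end{lem}

\begin{proof}
Choose $x_j\in\mathcal Z$ successively, with $\|F(x_j)\|\le2^{-j}\delta_0$ and $\|x_{j+1}-x_j\|\le3K\theta^{-3/2}(2^{-j}\delta_0)^{1/2}$. Sum the series and pass to the limit.
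\end{proof}

\section{Counting negative eigenvalues}

The spaces in this section are finite-dimensional and Euclidean. We use the formula $\Tr a_-=\max_{0\le e\le1}\bigl(-\Tr(ea)\bigr)$ for symmetric $a$.

If $aD=Db$ and $a\ge0$ on the orthogonal complement of the range of $D$, then every negative eigenvalue of $a$ comes from $b$. We need an approximate version that assumes nothing about the singular values of $D$.

\begin{lem}\label{lem:weights}
Let $a$ and $b$ be symmetric operators on $V$ and $\g$, and let $D\colon\g\to V$ be linear. Suppose $H\ge0$ on $V$ and $H_0\ge0$ on $\g$ satisfy
\[
a+H+DH_0D^*\ge0 .
\]
Then, for every $\zeta>0$,
\[
\Tr a_-\le\Tr b_-+\Tr H+\zeta^2\Tr H_0+\frac4\zeta\|aD-Db\|_1 .
\]
\end{lem}

\begin{proof}
Replacing $D$ by $D/\zeta$ and $H_0$ by $\zeta^2H_0$, we may assume $\zeta=1$. Put $\omega=\|aD-Db\|_1$ and
\[
S=(1+DD^*)^{-1/2},\qquad T=SD .
\]
These are contractions with $S^2+TT^*=1$. They are corners of $(1+\mathcal D^2)^{-1/2}$ and $\mathcal D(1+\mathcal D^2)^{-1/2}$, where
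\[
\mathcal D=\begin{bmatrix}0&D\\D^*&0\end{bmatrix}.
\]
The operator $c=a\oplus b$ has $\|[c,\mathcal D]\|_1=2\omega$. After complexifying, we get $\|[c,(\mathcal D\pm ir)^{-1}]\|_1\le2\omega/r^2$. For $r\ge1$, partial fractions give the same bound for the commutators of $c$ with $(\mathcal D^2+r^2)^{-1}$ and with $\mathcal D(\mathcal D^2+r^2)^{-1}$. Since
\[
(1+t^2)^{-1/2}=\frac2\pi\int_0^\infty\frac{du}{t^2+1+u^2},
\]
integration with $r^2=1+u^2$ shows that $\|aS-Sa\|_1$ and $\|aT-Tb\|_1$ are at most $2\omega$. Therefore
\[
a=SaS+TbT^*+\mathcal E,\qquad
\mathcal E=(aS-Sa)S+(aT-Tb)T^*,
\]
with $\|\mathcal E\|_1\le4\omega$. By hypothesis $SaS\ge-SHS-TH_0T^*$, and so
\[
-a\le SHS+TH_0T^*+Tb_-T^*-\mathcal E .
\]
Take the trace against the negative spectral projection of $a$.
\end{proof}

The next lemma removes a subspace on which constraints are imposed exactly.

\begin{lem}\label{lem:remove}
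Let $a,b,D$ be as above. Let $\iota\colon\g'\to V$ be an isometry, let $b'$ be symmetric on $\g'$, and put $W'=a\iota-\iota b'$. Let $\Pi=1-\iota\iota^*$, and let $a_0$ be the compression of $a$ to the range of $\Pi$. Then
\begin{align*}
\Tr a_-&\le\Tr(a_0)_-+\Tr b'_-+2\|W'\|_1,\\
\|a_0\Pi D-\Pi Db\|_1&\le\|aD-Db\|_1+\|D\|\,\|W'\|_1 .
\end{align*}
\end{lem}

\begin{proof}
Since $\Pi a\iota=\Pi W'$, we have
\begin{align*}
a&=\Pi a\Pi+\iota b'\iota^*+W'\iota^*+\iota W'^*\Pi,\\
\Pi a\Pi D-\Pi Db&=\Pi(aD-Db)-\Pi W'\iota^*D. \qedhere
\end{align*}
\end{proof}

\section{Commutators relative to a subalgebra}

\subsection{Positive margin}

As in \cite{LS2}, we pass to structured complex matrices. For $\A=\mathbb R$ or $\mathbb H$, the complexification of $\M_n(\A)$ is $\M_N(\mathbb C)$, where $N=n$ or $2n$. It carries an anti-automorphism $\tau$, the transpose or the dual respectively, and $\M_n(\A)=\{z:z^\tau=z^*\}$. We complexify $\mathcal N$ and $E$ and keep their names, so that $E$ commutes with $\tau$. Put
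\[
V=\{x\in\M_N(\mathbb C):x^\tau=x\},\qquad
\g=\{g\in\mathcal N:g^\tau=-g\}.
\]
For $\A=\mathbb C$, put $N=n$, $V=\M_N(\mathbb C)$ and $\g=\mathcal N$. In all three cases, $x=X_1+iX_2$ identifies the Hermitian pairs in $\M_n(\A)$ with $V$, and $[\g,V]\subseteq V$.

\begin{lem}\label{lem:marginOne}
Assume the hypotheses on $\mathcal N$ in Theorem~\ref{thm:relative}. Let $h\in\g$ be Hermitian with trace zero. Let $a$ and $b$ denote the action of $[h,\cdot\,]$ on $V$ and on $\g$. Then
\[
\Tr a_--\Tr b_-\ge\tfrac18\theta N\|h\|_1 .
\]
\end{lem}

\begin{proof}
Decompose $\mathbb C^N$ into the irreducible summands given by \eqref{eq:standard}. This partitions the indices of the eigenvalues $\lambda_i$ of $h$ into sets $J$ with $|J|\le(1-\theta)N$. Let $U$ be the sum of $|\lambda_i-\lambda_j|$ over ordered pairs in a common set, and let $U'$ be the sum over the other ordered pairs. The triangle inequality gives
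\[
(N-|J|)\sum_{i,j\in J}|\lambda_i-\lambda_j|\le2|J|\sum_{i\in J,\ l\notin J}|\lambda_i-\lambda_l| .
\]
Hence $\theta U\le2(1-\theta)U'$. As $\sum\lambda_i=0$, we have $U+U'\ge N\|h\|_1$, and so
\[
U'\ge\tfrac12\theta(U+U')\ge\tfrac12\theta N\|h\|_1 .
\]

Each complex eigenvalue of $a$ or $b$ counts twice over $\mathbb R$. If $\A=\mathbb C$, then $\Tr a_-=U+U'$ and $\Tr b_-\le U$, which finishes this case.

Otherwise each summand carries a nondegenerate bilinear form preserved by $\g$, so the eigenvalues in each $J$ are symmetric about $0$. For $\A=\mathbb R$, the space $V$ is the symmetric square of $\mathbb C^N$, and $\g$ is a sum of exterior squares, one for each $l$. For $\A=\mathbb H$ the two kinds of square are exchanged. The weights on a square are $\lambda_i+\lambda_j$, with $i\le j$ or $i<j$. Counting every summand only increases the total for $b$, so
\[
\Tr a_-=\tfrac12(U+U')\pm\|h\|_1,\qquad
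\Tr b_-\le\tfrac12U\mp\|h\|_1,
\]
with the upper signs for $\mathbb R$ and the lower for $\mathbb H$. The difference is at least $(\theta N/4\pm2)\|h\|_1$. In the quaternionic case $\theta N\ge16$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
We use Section~2 over $\mathbb C$, with $d=m=N$, $k=2$, $\mathcal Z=V$ and
\[
F(x)=E[x,x^*]+2iT=-2i\bigl(E[X_1,X_2]-T\bigr).
\]
By Lemma~\ref{lem:iterate}, and since $11\sqrt2\,K\le2\cdot10^7$, it is enough to rule out stuck points. Suppose there is one, and take $x,h,w,H,Q$ from Lemma~\ref{lem:stuck}.

The matrix $h$ is a function of $F(x)$, so it lies in $\mathcal N$. When $\tau$ is present, $F(x)^\tau=-F(x)$. Then $\tau$ exchanges the two terms defining $h$, and $h^\tau=-h$. Thus $h\in\g$ in all cases. Let $a,b$ be as in Lemma~\ref{lem:marginOne}.

Define $D\colon\g\to V$ by $Dg=[g,x]$, so that $D^*\eta=E[\eta,x^*]$, and put $\Lambda g=g+g^*$. For $\eta\in V$,
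\[
Z=\Lambda D^*\eta+E[\eta,\eta^*],\qquad
\Tr(hZ)=2\langle[h,x],\eta\rangle+\langle a\eta,\eta\rangle .
\]
The linear terms in \eqref{eq:variation} must cancel. So $[h,x]$ is the orthogonal projection $w_0$ of $w$ onto $V$. This is $w$ or $(w+w^\tau)/2$, and hence $\|w_0\|_1\le\|w\|_1$. The quadratic terms then give
\[
a+H+DH_0D^*\ge0\quad\text{on }V,
\]
where $H$ is compressed to $V$, and $H_0=\Lambda^*Q\Lambda$ has trace at most $64kN/\delta$. By the Jacobi identity $(aD-Db)g=[g,w_0]$, so $\|aD-Db\|_1\le2kN\|w\|_1$.

Combining Lemmas~\ref{lem:marginOne} and \ref{lem:weights} with \eqref{eq:bounds} and \eqref{eq:small}, we get
\[
\frac{\theta N}8\le2N\Bigl(21\frac\delta{s^2}+64\frac{\zeta^2}\delta+8\frac{\|w\|_1}\zeta\Bigr)<\frac{\theta N}{20}.
\]
This is a contradiction.
\end{proof}

\subsection{Small margin}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
The largest block of $\mathcal N$ has multiplicity one. So $\mathcal N=\M_{n-r}(\mathbb C)\oplus\mathcal N'$ with $r=\theta n$. Let $q=\lfloor(n-r)/2r\rfloor$, which is at least $1/(4\theta)$. On $\mathbb C^q$ let $Se_j=(j/q)^{1/2}e_{j+1}$ for $j<q$, and $Se_q=0$. Then
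\[
[S,S^*]=e_qe_q^*-\tfrac1qI .
\]
Let $A\in\M_{n-r}(\mathbb C)$ be the direct sum of $r$ copies of $S+I$, $r$ copies of $S^*-I$, and a zero block. Let the $r$ columns of $G$ be the vectors $e_q$ in the copies of $S+I$, and let those of $B$ be the vectors $e_q$ in the copies of $S^*-I$. Put
\[
x=X_1+iX_2=\begin{bmatrix}A&B\\G^*&0\end{bmatrix}.
\]
Then $\|x\|\le3$. The diagonal blocks of $[x,x^*]$ are $[A,A^*]+BB^*-GG^*$, of norm $1/q$, and $G^*G-B^*B=0$. Hence $\|E[X_1,X_2]\|=1/(2q)\le2\theta$.

Suppose $Y_1,Y_2$ is a representation of $\mathcal C_0$ within $1/20$ of this pair. The corresponding blocks $A',B',G'$ of $Y_1+iY_2$ are within $1/10$ of $A,B,G$, and $[A',A'^*]+B'B'^*-G'G'^*=0$. Multiply by $A'$ and take the trace. As $\Tr(A'[A',A'^*])=0$, we find
\[
\Tr(B'^*A'B')=\Tr(G'^*A'G').
\]
However, $B^*AB=-I$ and $G^*AG=I$. The perturbation changes each of these by at most $(1.1)^2(2.1)-2<1$ in norm. So the left side is negative and the right side is positive.
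\end{proof}

\section{Coisometries and conditional expectations}

Fix $\mathcal B\subseteq\M_m(\A)$ with $\theta=\theta(d,\mathcal B)>0$. Then $d<m$, and $n_l/m_l\le d$ for every $l$. We impose one relation exactly and treat the other as the defect:
\[
\mathcal Z=\bigl\{x:E(x^*x)=\tfrac dmI\bigr\},\qquad F(x)=xx^*-I .
\]
Note that $\Tr F=0$ on $\mathcal Z$.

In the next three lemmas, $x\in\mathcal Z$ has $\|F(x)\|\le5\delta\le1$, so $\|x\|\le2$. We are given Hermitian $h\in\M_d(\A)$ and $h'\in\mathcal B$, with $\Tr h=0$ and $1\le\|h\|_1\le2$. Put
\[
w=hx-xh',\qquad\gamma=20\delta+4\|w\|_1 .
\]
Let $a$ be the operator $\eta\mapsto h\eta-\eta h'$ on $\M_{d,m}(\A)$. Let $b=[h,\cdot\,]$ on $\M_d(\A)$ and $b'=[h',\cdot\,]$ on $\mathcal B$.

First we show that $h$ and $h'$ have nearly the same distribution of eigenvalues.

\begin{lem}\label{lem:distribution}
Let $\phi(t)=\Tr(h-t)_+$ and $\psi(t)=\frac dm\Tr(h'-t)_+$. Then $|\phi(t)-\psi(t)|\le\gamma$ for all real $t$, and $\frac dm|\Tr h'|\le\gamma/2$.
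\end{lem}

\begin{proof}
For $g\in\mathcal B$ we have $\frac dm\Tr g=\Tr(xgx^*)$. Thus
\[
\tfrac dm\Tr h'=\Tr(hF(x))-\Tr(wx^*),
\]
which proves the second claim.

Put $\chi(t)=\Tr((h-t)_+xx^*)$, and let $e,e'$ be the positive spectral projections of $h-t$ and $h'-t$. From $(h-t)x=x(h'-t)+w$ we get
\begin{align*}
\chi(t)&\le\Tr\bigl(ex(h'-t)x^*\bigr)+2\|w\|_1\le\psi(t)+2\|w\|_1,\\
\psi(t)&\le\Tr\bigl((h-t)xe'x^*\bigr)+2\|w\|_1\le\chi(t)+2\|w\|_1 .
\end{align*}
For $t\ge0$ we have $|\chi(t)-\phi(t)|\le5\delta\phi(t)\le10\delta$, so $|\phi(t)-\psi(t)|\le\gamma/2$. For $t<0$, apply this estimate to $-h,-h',-t$. Then use $u_+=u+u_-$ and the second claim.
\end{proof}

\begin{lem}\label{lem:marginTwo}
$\Tr a_--\Tr b_--\Tr b'_-\ge km\,(\theta/2-4\gamma)$.
\end{lem}

\begin{proof}
Let $\lambda_1,\dots,\lambda_d$ and $\nu_1,\dots,\nu_m$ be the eigenvalues of $h$ and $h'$. Put
\[
G=\frac1d\sum_i\phi(\lambda_i)=\frac1{2d}\sum_{i,i'}|\lambda_i-\lambda_{i'}|\ge\frac12\|h\|_1\ge\frac12 .
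\]
Then $\Tr b_-=kdG$, while
\begin{equation}\label{eq:aminus}
\frac{\Tr a_-}{km}=\frac1m\sum_{i,j}(\nu_j-\lambda_i)_+=\frac1d\sum_i\psi(\lambda_i)\in[G-\gamma,\,G+\gamma].
\end{equation}

Let $p_l(t)$ be the fraction of the eigenvalues in the $l$-th block of $h'$ that exceed $t$. The fraction for all of $h'$ is $p=\sum_l(n_lm_l/m)p_l$. The $l$-th block contributes $kn_l^2\int p_l(1-p_l)\,dt$ to $\Tr b'_-$. This is zero if $n_l=1$, and otherwise $n_l^2\le\beta n_lm_l$. By concavity,
\[
\frac{\Tr b'_-}{km}\le\beta\int p(1-p)\,dt
=\frac\beta{m^2}\sum_{j,j'}(\nu_j-\nu_{j'})_+
=\frac\beta d\cdot\frac1m\sum_j\psi(\nu_j).
\]
By Lemma~\ref{lem:distribution} and \eqref{eq:aminus},
\[
\frac1m\sum_j\psi(\nu_j)\le\gamma+\frac1m\sum_{i,j}(\lambda_i-\nu_j)_+
=\gamma+\frac{\Tr a_-}{km}-\frac dm\Tr h'\le G+3\gamma .
\]
Since $\beta<d$, the left side of the lemma is at least $km(\theta G-4\gamma)$.
\end{proof}

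\begin{lem}\label{lem:isometry}
The map $\iota\colon\mathcal B\to\M_{d,m}(\A)$ given by $\iota g=(m/d)^{1/2}xg$ is an isometry, and $\|a\iota-\iota b'\|_1\le km\|w\|_1$.
\end{lem}

\begin{proof}
The first claim restates $x\in\mathcal Z$. Direct computation gives
\[
(a\iota-\iota b')g=(m/d)^{1/2}wg .
\]
By the singular value decomposition, it suffices to show that $g\mapsto uv^*g$ has trace norm at most $k(md)^{1/2}$ on $\mathcal B$, for unit vectors $u$ and $v$.

This map has rank at most $km$. As $g$ runs through the orthonormal basis of $\mathcal B$ made from matrix units,
\[
\sum_g gg^*=\bigoplus_l\frac{kn_l}{m_l}I\le kd\,I .
\]
So the squared Frobenius norm of the map is at most $kd$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coisometry}]
Given a representation $x$ of $\mathcal P_\epsilon$, put $x_0=x\bigl(\frac mdE(x^*x)\bigr)^{-1/2}$. Then $x_0\in\mathcal Z$, $\|x_0-x\|\le\epsilon$ and $\|F(x_0)\|\le3\epsilon\le\theta/K$. As $1+11\sqrt3\,K\le2\cdot10^7$, Lemma~\ref{lem:iterate} reduces us to ruling out stuck points for $\delta\le\theta/K$. Suppose there is one, and now let $x,h,w,H,Q$ be as in Lemma~\ref{lem:stuck}.

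The map $x\mapsto E(x^*x)$, into the Hermitian part of $\mathcal B$, has derivative $\frac{2d}mg$ in the direction $xg$ for Hermitian $g\in\mathcal B$. So $\mathcal Z$ is a manifold. Its tangent space at $x$ is the orthogonal complement of these directions, and it contains $V_0=(x\mathcal B)^\perp$.

Define $D\colon\M_d(\A)\to\M_{d,m}(\A)$ by $Dg=gx$, and put $\Lambda g=g+g^*$. Then $\|D\|\le2$, and in \eqref{eq:variation},
\[
Z=\Lambda D^*\eta+\eta\eta^*,\qquad
\Tr(hZ)=2\langle hx,\eta\rangle+\langle h\eta,\eta\rangle .
\]
The linear term $2\langle hx-w,\eta\rangle$ vanishes on the tangent space. Hence $hx-xh'=w$ for some Hermitian $h'\in\mathcal B$, and the three preceding lemmas apply.

For $x+\eta\in\mathcal Z$ we have $2\langle xh',\eta\rangle+\langle\eta h',\eta\rangle=0$. Subtracting this from \eqref{eq:variation} removes the linear terms. Along smooth curves in $\mathcal Z$, the quadratic terms then show that $a+H+DH_0D^*$ is nonnegative as a form on $V_0$. Here $H_0=\Lambda^*Q\Lambda$ has trace at most $64kd/\delta$. Also $(aD-Db)g=gw$, so $\|aD-Db\|_1=kd\|w\|_1$.

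Let $\Pi$ be the projection onto $V_0$. Apply Lemma~\ref{lem:weights} on $V_0$, to the compressions of $a$ and $H$ and the map $\Pi D$. Together with Lemmas~\ref{lem:remove} and \ref{lem:isometry}, this yields
\[
\frac{\Tr a_--\Tr b_--\Tr b'_-}{km}
\le2\|w\|_1+21\frac\delta{s^2}+64\frac{\zeta^2}\delta+12\frac{\|w\|_1}\zeta .
\]
Now use Lemma~\ref{lem:marginTwo}, the bound $\zeta\le1$, and \eqref{eq:small}:
\[
\frac\theta2\le80\delta+21\frac\delta{s^2}+64\frac{\zeta^2}\delta+30\frac{\|w\|_1}\zeta
\le\theta\Bigl(\frac{144}K+\frac{21}{K^2}+\frac{90}{\sqrt K}\Bigr)<\frac\theta{10}.
\]
This is a contradiction.
\end{proof}

\section{Frames, channels and sums of projections}

\begin{proof}[Proof of Theorem~\ref{thm:Paulsen}]
Take $\mathcal B$ to be the diagonal matrices, so that $\theta=1-d/m$. Exact frames exist for all $m\ge d$, since the Schur--Horn theorem provides a real projection of rank $d$ with constant diagonal. Any $x$ with $\|x\|\le2$ is within $3$ of each of them.

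Suppose $m\ge2d$, so $\theta\ge\frac12$. For small $\epsilon$ use Theorem~\ref{thm:coisometry}, and otherwise use the preceding remark. We get an absolute constant $C_1$ such that, for every $\epsilon>0$, a representation of $\mathcal P_\epsilon$ of norm at most $2$ is within $C_1\epsilon^{1/2}$ of an exact frame. Since $\|y-x\|_2^2\le d\|y-x\|^2$, both estimates follow.

For $m<2d$ we pass to the Naimark complement, as in \cite{CC}. We may assume $\epsilon\le\frac13$. Replacing $x$ by $(xx^*)^{-1/2}x$ moves it by at most $\epsilon$ and leaves the squared column norms within $3\epsilon d/m$ of $d/m$. So assume $xx^*=I$. Put $d'=m-d$, and choose $z\in\M_{d',m}(\A)$ with $zz^*=I$ and $z^*z=I-x^*x$. Then $z$ is a representation of $\mathcal P_{\epsilon'}$, with $\epsilon'=3\epsilon d/d'$. By the first case there is an exact frame $z'$ with
\[
\|z'-z\|^2\le3C_1^2\epsilon d/d',\qquad\|z'-z\|_2^2\le3C_1^2\epsilon d .
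\]

The projection $P'=I-z'^*z'$ has rank $d$ and constant diagonal. Write $xP'=(xP'x^*)^{1/2}y$ with $yy^*=I$ and $y^*y=P'$. Then $y$ is an exact frame. If $c_i$ are the singular values of $xP'$, those of $xP'-y$ are $1-c_i$, and those of $x(I-P')$ are $(1-c_i^2)^{1/2}\ge1-c_i$. Also $x(I-P')=x(z'-z)^*z'$, because $xz^*=0$. Hence $\|y-x\|\le2\|z'-z\|$, and the same holds in the Frobenius norm. This proves the upper bounds.

For optimality we use the usual direct sum example. Suppose $m$ is even and $d_\pm=d(1\pm\epsilon)/2$ are positive integers with $d_+\le m/2$. Let $x=x_+\oplus x_-$, where $x_\pm$ is an exact frame of $m/2$ vectors in $\A^{d_\pm}$. Then $x$ is a representation of $\mathcal P_\epsilon$. Let $y$ be any exact frame, put $P=x^*x$ and $P'=y^*y$, and let $e$ project onto the first $m/2$ coordinates. Since $Pe$ is a subprojection of both $P$ and $e$,
\[
\frac{\epsilon d}2=\Tr(Pe)-\Tr(eP')\le\Tr\bigl(P(I-P')\bigr)=\|(x-y)(I-P')\|_2^2 .
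\]
The last matrix has rank at most $\min(d,m-d)$. Therefore
\[
\|x-y\|_2^2\ge\frac{\epsilon d}2,\qquad
\|x-y\|^2\ge\frac{\epsilon m}{4(m-d)}. \qedhere
\]
\end{proof}

The operator version of the Paulsen problem was studied in \cite{KLLR}, with bounds polynomial in the dimension. Here is a dimension-free form.

\begin{cor}
There is an absolute constant $C$ with the following property. Let $r\ge3$ and $\epsilon\le1$, and let $A_1,\dots,A_r\in\M_n(\A)$ satisfy
\[
\Bigl\|\sum A_iA_i^*-I\Bigr\|\le\epsilon,\qquad
\Bigl\|\sum A_i^*A_i-I\Bigr\|\le\epsilon .
\]
Then there are $B_1,\dots,B_r\in\M_n(\A)$ with $\sum B_iB_i^*=\sum B_i^*B_i=I$ and
\[
\Bigl\|\sum(B_i-A_i)(B_i-A_i)^*\Bigr\|\le C\epsilon .
\]
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:coisometry} to the row $x=[A_1\ \cdots\ A_r]$ and $\mathcal B=\M_n(\A)\otimes I_r$. The margin is at least $1-2/r\ge\frac13$. If $\epsilon$ is too large for that theorem, take $B_i=r^{-1/2}I$.
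\end{proof}

Over $\mathbb C$, it follows that $X\mapsto\sum A_iXA_i^*$ is within $O(\epsilon^{1/2})$, in the completely bounded norm, of a unital channel with the same number of Kraus operators.

\begin{cor}
Let $P_1,\dots,P_r\in\M_d(\A)$ be projections of ranks $n_l\ge1$. Put $\alpha=\sum n_l/d$, and suppose
\[
\theta=1-\frac1\alpha-\max_l\frac{n_l}d>0,\qquad
\Bigl\|\sum P_l-\alpha I\Bigr\|\le\delta\le10^{-7}\alpha\theta .
\]
Then there are projections $P'_l\in\M_d(\A)$ with $\sum P'_l=\alpha I$ and
\[
\|P'_l-P_l\|\le4\cdot10^7\,\theta^{-3/2}\delta^{1/2}.
\]
\end{cor}

\begin{proof}
Write $P_l=v_lv_l^*$ with $v_l$ an isometry. Apply Theorem~\ref{thm:coisometry} to $x=\alpha^{-1/2}[v_1\ \cdots\ v_r]$, with $\mathcal B=\bigoplus\M_{n_l}(\A)$ and $\epsilon=\delta/\alpha$. The blocks of $\alpha^{1/2}y$ are isometries, and their range projections are as required.
\end{proof}

For equal ranks, $\theta>0$ means $\alpha^2-r\alpha+r<0$. By \cite{KRS}, this describes exactly the interior of the set of scalars that are sums of $r$ projections on a complex Hilbert space.

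\section{Discussion}

The argument needs a positive margin. It therefore does not reprove Lin's theorem or the theorems of \cite{LS1,LS2}, whose relations lie at the threshold of the eigenvalue count.

Over $\mathbb C$, rescaling the example of Theorem~\ref{thm:counter} shows that the constant in Theorem~\ref{thm:relative} must grow at least like $\theta^{-1/2}$. Our upper bound grows like $\theta^{-3/2}$, and we do not know the correct power. For frames, the Naimark complement closes this gap. We also do not know whether the restriction $\theta n\ge8$ over $\mathbb H$ is needed.

Finally, our corrections may couple any two coordinates. For projections that come from a lattice model, it remains to be seen whether the density can be corrected while keeping the decay of the matrix entries.

\begin{thebibliography}{99}

\bibitem{ALO} Z. Allen-Zhu, Z. Liao and L. Orecchia, \emph{Spectral sparsification and regret minimization beyond matrix multiplicative updates}, STOC 2015; arXiv:1506.04838.

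\bibitem{BSS} J. Batson, D. A. Spielman and N. Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. 41 (2012).

\bibitem{BC} B. G. Bodmann and P. G. Casazza, \emph{The road to equal-norm Parseval frames}, J. Funct. Anal. 258 (2010).

\bibitem{CC} J. Cahill and P. G. Casazza, \emph{The Paulsen problem in operator theory}, Oper. Matrices 7 (2013).

\bibitem{CFM} P. G. Casazza, M. Fickus and D. G. Mixon, \emph{Auto-tuning unit norm frames}, Appl. Comput. Harmon. Anal. 32 (2012).

\bibitem{DHK} A. Dor-On, L. Hall and I. Kachkovskiy, \emph{On almost commuting unitary matrices}, arXiv:2510.03674.

\bibitem{Ek} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974).

\bibitem{HM} L. Hamilton and A. Moitra, \emph{The Paulsen problem made simple}, Israel J. Math. 246 (2021).

\bibitem{KS} I. Kachkovskiy and Y. Safarov, \emph{Distance to normal elements in $C^*$-algebras of real rank zero}, J. Amer. Math. Soc. 29 (2016).

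\bibitem{Ki} F. C. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem{KRS} S. A. Kruglyak, V. I. Rabanovich and Yu. S. Samoilenko, \emph{On sums of projections}, Funct. Anal. Appl. 36 (2002).

\bibitem{KLLR} T. C. Kwok, L. C. Lau, Y. T. Lee and A. Ramachandran, \emph{The Paulsen problem, continuous operator scaling, and smoothed analysis}, STOC 2018.

\bibitem{LWZ} L. C. Lau, R. Wang and H. Zhou, \emph{Spectral sparsification by deterministic discrepancy walk}, arXiv:2408.06146.

\bibitem{Lin} H. Lin, \emph{Almost commuting selfadjoint matrices and applications}, Fields Inst. Commun. 13 (1997).

\bibitem{LS1} T. A. Loring and A. P. W. S\o rensen, \emph{Almost commuting self-adjoint matrices: the real and self-dual cases}, Rev. Math. Phys. 28 (2016).

\bibitem{LS2} T. A. Loring and A. P. W. S\o rensen, \emph{Almost commuting unitary matrices related to time reversal}, Comm. Math. Phys. 323 (2013).

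\bibitem{Ra} A. Ramachandran, \emph{Geodesic convex analysis of group scaling for the Paulsen problem and the tensor normal model}, Ph.D. thesis, University of Waterloo, 2021.

\end{thebibliography}

\end{document}
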